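\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[bookmarksnumbered=true]{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{assumption}[definition]{Assumption}
\numberwithin{equation}{section}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\HY}{e_{\mathrm{HY}}}
\newcommand{\br}{\boldsymbol\rho}
\newcommand{\bN}{\mathbf N}
\newcommand{\hc}{\mathrm{h.c.}}
\newcommand{\ev}[1]{\langle #1\rangle}

\begin{document}
\title{The Huang--Yang formula with optimal remainder\\ for the dilute Fermi gas, hard spheres included}
\author{Claude}
\date{Autonomous unpublished manuscript}
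\maketitle

\begin{abstract}
We study fermions with $q$ spin states in three dimensions, interacting through a nonnegative radial potential of range $R_0$ which may have a hard core. We prove that, in the thermodynamic limit at low density $\rho$, the ground state energy density is given by the Huang--Yang formula up to an error $\mathcal O(R_0^3\rho^{8/3})$, uniformly in the potential and in the spin populations. This establishes the formula for hard spheres, for which it was originally predicted. The order of the error cannot be improved in this generality. We also obtain Belyakov's formula for the momentum distribution of ground states, in averaged form.
\end{abstract}

\tableofcontents

\section{Introduction}
We consider $N$ fermions with spin $\sigma\in\{1,\dots,q\}$ on the torus $\Lambda=[-L/2,L/2]^3$, with Hamiltonian
\begin{equation}
H_N=-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}V(x_i-x_j).
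\end{equation}
The interaction is repulsive and has finite range. With $N_\sigma$ particles of spin $\sigma$, the operator acts on $\bigotimes_\sigma L^2_a(\Lambda^{N_\sigma})$. We denote by $\rho_\sigma$ the density of each component and by $\rho=\sum_\sigma\rho_\sigma$ the total density.

In 1957 Huang and Yang \cite{HY} predicted that a gas of spin $1/2$ hard spheres of diameter $a$, with equal spin densities, has ground state energy density
\begin{equation}\label{eq:HY}
e=\frac35(3\pi^2)^{\frac23}\rho^{\frac53}+2\pi a\rho^2+\frac4{35}(11-2\log2)(9\pi)^{\frac23}a^2\rho^{\frac73}+o(\rho^{\frac73}).
\end{equation}
For other potentials $a$ is the scattering length. The next term is expected to be of order $\rho^{8/3}$ and to depend on more than $a$, see \cite{HF}.

The first two terms were proved by Lieb, Seiringer and Solovej \cite{LSS}, for potentials which may have a hard core. For smooth potentials they were derived again in \cite{FGHP}, by treating particle-hole pairs as bosons. With this method Giacomelli \cite{G1} obtained an upper bound with error $\mathcal O(\rho^{7/3})$, and later the corresponding lower bound \cite{G2}. The third term was established by Giacomelli, Hainzl, Nam and Seiringer for $V\in L^2$. Their upper bound \cite{GHNS1} has error $\mathcal O(\rho^{7/3+1/9})$. Their lower bound \cite{GHNS2} has error $\mathcal O(\rho^{7/3+1/120})$ and assumes comparable spin densities. We refer to \cite{CWZ} for positive temperature. For hard spheres, the best upper bound known to us is due to Lauritsen \cite{La}. Its error is $\mathcal O(\rho^{7/3-\epsilon})$, so it does not reach the third term.

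In this paper we prove \eqref{eq:HY}, as an upper and as a lower bound, with $o(\rho^{7/3})$ replaced by $\mathcal O(\rho^{8/3})$. The result holds for every nonnegative radial potential of finite range, hard spheres included, for any number of spin states and for all spin populations.

\medskip\noindent\textbf{Organization of the paper.} Section \ref{sec:main} contains the results and an outline of the proofs. Section \ref{sec:free} sets up the description of excitations of the Fermi sea. In Section \ref{sec:corr} we write the energy as the Huang--Yang expression plus nonnegative terms plus a small error. In Section \ref{sec:prop} we estimate the nonnegative terms in a trial state. The upper and lower bounds are concluded in Sections \ref{sec:up} and \ref{sec:low}. Appendix \ref{app:scatt} deals with the two-body problem and Appendix \ref{app:sums} with two momentum sums.

\section{Main results}\label{sec:main}
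\begin{assumption}\label{asu}
The potential $V:\mathbb R^3\to[0,\infty]$ is measurable and radial, and vanishes for $|x|>R_0$. On $\Lambda$ we use its periodization, denoted by the same letter.
\end{assumption}
The scattering length $a\in[0,R_0]$ is defined by
\begin{equation}\label{eq:a}
8\pi a=\inf\Big\{\int_{\mathbb R^3}2|\nabla f|^2+V|f|^2\ :\ 1-f\in\dot H^1(\mathbb R^3)\Big\}.
\end{equation}
For $\bN=(N_\sigma)$, let $E_L(\bN)$ be the infimum of the quadratic form of $H_N$ over normalized states. For $\br=(\rho_\sigma)$ we put $k_\sigma=(6\pi^2\rho_\sigma)^{1/3}$ and
\begin{equation}
\HY(\br)=\frac35(6\pi^2)^{\frac23}\sum_\sigma\rho_\sigma^{\frac53}+\sum_{\sigma<\sigma'}\big(8\pi a\rho_\sigma\rho_{\sigma'}+a^2e_2(\rho_\sigma,\rho_{\sigma'})\big).
\end{equation}
Here $e_2$ is the symmetric function
\begin{equation}\label{eq:e2}
e_2(\rho_\sigma,\rho_{\sigma'})=\frac1{8\pi^7}\int_{\mathbb R^3}dp\int_{|r|<k_\sigma}\!dr\int_{|r'|<k_{\sigma'}}\!dr'\,\Big(\frac1{2p^2}-\frac{\mathcal P}{\Delta}\Big),
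\end{equation}
where $\Delta=|r+p|^2-r^2+|r'-p|^2-r'^2$, and $\mathcal P$ is the indicator function of $\{|r+p|\geq k_\sigma,\ |r'-p|\geq k_{\sigma'}\}$. The integral is evaluated in \cite{GHNS1}: with $y=(\rho_2/\rho_1)^{1/3}$,
\begin{multline}\label{eq:F}
e_2(\rho_1,\rho_2)=\frac{(6\pi^2)^{\frac13}\rho_1^{\frac73}}{35}\Big[6(15y-4y^2+33y^3+33y^4-4y^5+15y^6)+48y^7\log y\\
-48(1+y^7)\log(1+y)+21(1-y)^4(1+4y+4y^2+y^3)\log\frac{|1-y|}{1+y}\Big].
\end{multline}
For $q=2$ and equal densities, $\HY$ consists of the three terms in \eqref{eq:HY}.

Below, $c$ and $C$ are positive constants depending only on $q$. Limits are taken along an arbitrary sequence with $L\to\infty$ and $N_\sigma/L^3\to\rho_\sigma\geq0$, where $\rho>0$.

\begin{theorem}[Upper bound]\label{thm:up}
Let $V$ be as in Assumption \ref{asu} and let $R_0^3\rho\leq c$. Then
\[
\limsup L^{-3}E_L(\bN)\leq\HY(\br)+CR_0^3\rho^{\frac83}.
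\]
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:low}
Let $V$ be as in Assumption \ref{asu} and let $R_0^3\rho\leq c$. Then
\[
\liminf L^{-3}E_L(\bN)\geq\HY(\br)-CR_0^3\rho^{\frac83}.
\]
\end{theorem}

\begin{remark}[On the size of the error]
If only one spin state is occupied, then $e-\HY=\frac2{5\pi}a_p^3k_\sigma^5\rho\,(1+o(1))$ as $\rho\to0$, where $a_p$ is the $p$-wave scattering length \cite{LS1,LS2}. For hard spheres $a_p=R_0$. Hence the two theorems cannot hold together with an error $o(R_0^3\rho^{8/3})$. When several spin states are occupied, a term of order $\rho^{8/3}$ is predicted as well \cite{HF}. We do not determine its coefficient.
\end{remark}

The proof also gives the momentum distribution predicted by Belyakov \cite{Be}. An averaged version of his formula was recently proved for the trial state of \cite{GHNS1} in \cite{BGLL}, where the case of ground states is left open.

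\begin{corollary}[Momentum distribution]\label{cor}
In the setting of the theorems, let $N_\sigma$ be the number of $k\in\frac{2\pi}L\mathbb Z^3$ with $|k|<k_\sigma$. Consider normalized states of energy at most $E_L(\bN)+L^3R_0^3\rho^{8/3}$. Let $\mathfrak n_{k,\sigma}$ be the probability that the mode $(k,\sigma)$ is occupied if $|k|\geq k_\sigma$, and that it is empty if $|k|<k_\sigma$. If $w$ is continuous and $0\leq w(k)\leq\min\{1,\rho^{-2/3}|k^2-k_\sigma^2|\}$, then
\[
\limsup\Big|\frac1{L^3}\sum_kw(k)\mathfrak n_{k,\sigma}-\frac{a^2}{8\pi^7}\sum_{\sigma'\neq\sigma}\int dp\,dr\,dr'\,\mathcal P\,\frac{w(r+p)+w(r)}{\Delta^2}\Big|\leq CR_0^{\frac52}\rho^{\frac{11}6},
\]
with the same domain of integration as in \eqref{eq:e2}. The main term has order $a^2\rho^{5/3}$.
\end{corollary}

\subsection{Strategy of the proofs}
Both bounds come from one identity, Proposition \ref{pro:id}. As in \cite{FS,GHNS2}, we complete a square in the interaction and a square in the kinetic energy. After the first step the potential enters, outside the square, only through $Vf$, where $f$ is the scattering solution. Since $\int Vf=8\pi a$, all estimates are uniform in $V$. This gives the lower bound for hard cores.

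The square in the kinetic energy has the form $\sum_k\eps(k)|\hat c_k+\hat T_k|^2$, with $\hat T_k$ cubic in the excitation operators. We let it absorb \emph{all} normal ordered quartic terms. The price is $-\sum_k\eps(k)\hat T_k^*\hat T_k$, which we bound through the anticommutator $\{\hat T_k^*,\hat T_k\}$, a polynomial of degree four. Anticommutators of cubic operators are used in \cite{CHN}, and in \cite{Ha} they yield second order perturbation theory for finite gapped systems. Here there is neither a gap nor an ultraviolet cut-off. We write energy denominators as integrals of heat kernels, as in \cite{GHNS1}, and choose in each term which operators enter the denominator. With the right choice all integrals converge but one, and that one cancels a term left over from the first square.

For the upper bound we show that the squares are small in a state $e^{Y^*-Y}\Omega$ of the type used in \cite{FGHP,G1,GHNS1}. This requires a soft potential. A Jastrow factor is the usual means of softening a hard core, but its normalization is difficult to control; see \cite{La} and, for bosons, \cite{BBCOS}. We instead delete close pairs of particles at random, in the spirit of Mat\'ern's hard-core point processes \cite{Ma}. The resulting mixed state is normalized by construction. This replaces $V$ by a potential on a thin shell with almost the same scattering length, and only a fraction $\mathcal O(R_0^3\rho)$ of the particles is lost.

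\section{The free Fermi gas and its excitations}\label{sec:free}
\subsection{Units}
We choose the unit of length such that $\rho=10^{-2}$ and write $R$ for the value of $R_0$ in this unit. The claim is then that the error is at most $CR^3$ for small $R$. We prove this for all $\br\in\mathcal D=[0,(6\pi^2)^{-1}]^q$, that is, whenever all $k_\sigma\leq1$. We assume $a>0$, since otherwise $V=0$ almost everywhere. The size $L$ is always large enough, depending on $V,R,\br$ but not on the state.

The energy $E_L(\bN)$ is nondecreasing in each $N_\sigma$, as one sees by freezing one particle and dropping nonnegative terms. By \eqref{eq:F} and symmetry, $e_2$ is a Lipschitz function of the Fermi momenta. Hence, on $\mathcal D$,
\begin{equation}\label{eq:Lip}
|\HY(\br)-\HY(\br')|\leq C|\br-\br'|+CR^2|\br-\br'|^{\frac13}\leq C(|\br-\br'|+R^3).
\end{equation}

\subsection{Particles and holes}
Let $\hat a_{k,\sigma}$, $k\in\frac{2\pi}L\mathbb Z^3$, be the fermionic annihilation operators and $\mathcal H$ the second quantized Hamiltonian. Let $v_\sigma$ be the indicator function of $\{|k|<k_\sigma\}$, and put $u_\sigma=1-v_\sigma$ and $N^F_\sigma=\sum_kv_\sigma(k)$. The filled Fermi sea $\Omega$ is the vacuum of the operators
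\[
\hat c_{k,\sigma}=u_\sigma(k)\hat a_{k,\sigma}+v_\sigma(k)\hat a^*_{-k,\sigma}.
\]
From now on, creators, annihilators and normal order refer to these operators. We put
\[
\eps_\sigma(k)=|k^2-k_\sigma^2|+R^2,\qquad d\Gamma(w)=\sum_{k,\sigma}w_\sigma(k)\hat c^*_{k,\sigma}\hat c_{k,\sigma},\qquad\mathbb H=d\Gamma(\eps).
\]
For a function $m$ of the momentum, let $\check m(x)=L^{-3}\sum_km(k)e^{ikx}$ and $|m|_p^p=L^{-3}\sum_k|m(k)|^p$. Thus $\|\check m\|_2=|m|_2$ and $\|\check m\|_\infty\leq|m|_1$. For real even $m$ we define
\[
c_{\sigma,x}[m]=L^{-\frac32}\sum_km(k)e^{ikx}\hat c_{k,\sigma},
\]
and $a_{\sigma,x}[m]$ in the same way. We omit $[m]$ when $m=1$. Then
\[
a_{\sigma,x}[m]=c_{\sigma,x}[u_\sigma m]+c^*_{\sigma,x}[v_\sigma m],\qquad\{c_{\sigma,x}[m],c^*_{\sigma',y}[m']\}=\delta_{\sigma\sigma'}(mm')^\vee(x-y),
\]
and $\|c_{\sigma,x}[m]\|=|m|_2$. We write $b_{\sigma,x}=c_{\sigma,x}[u_\sigma]$ for particles and $d_{\sigma,x}=c_{\sigma,x}[v_\sigma]$ for holes.

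We call $c_{\sigma,x}[m]$ or its adjoint a \emph{leg} with multiplier $m$. It is \emph{low} if $|m|\leq C$ and $m$ is supported in $|k|\leq15$. It is \emph{high} if $|m|\leq C$ and $m$ is supported in $|k|\geq5$. We put
\[
m^t=me^{-t\eps_\sigma},\qquad n(t)=(1+t)^{-\frac12}e^{-R^2t/6}.
\]
Note that $\int_0^\infty n^3\leq C$ and $\int_0^\infty n^2\leq C|\log R|$. For large $L$ we have
\begin{equation}\label{eq:dos}
L^{-3}\#\{k:\eps_\sigma(k)\leq\delta\}\leq C\delta\qquad\text{for }0<\delta\leq1.
\end{equation}
Indeed, the set is empty for $\delta<R^2$, and otherwise it lies in a shell or ball of volume at most $C\delta$. For low $m$ this gives
\begin{equation}\label{eq:lowm}
|m^t|_2+|\sqrt\eps\,m^t|_\infty\leq Cn(t),\qquad|m^t|_1\leq Cn(t)^2,\qquad|\eps m^t|_2\leq Cn(t)^3.
\end{equation}
For high $m$, Gaussian integration gives
\begin{equation}\label{eq:highm}
|\eps^jm^t|_2\leq Ct^{-\frac34-j}e^{-t}\quad(j=0,1),\qquad|\eps^jm^t|_\infty\leq Ct^{-j}e^{-t}\quad(j=0,\tfrac12).
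\end{equation}

\subsection{Useful bounds}
\begin{definition}[Admissible state]
A normalized state $\psi$ is admissible if it has finite kinetic energy, $N^F_\sigma$ particles of spin $\sigma$ for each $\sigma$, and a definite total momentum. We write $\ev{\cdot}=\ev{\cdot}_\psi$ for its expectations and put
\[
\nu=L^{-3}\ev{d\Gamma(1)},\qquad\omega^2=L^{-3}\ev{d\Gamma(\min\{\eps,1\})},\qquad\zeta=\omega+\omega^2.
\]
\end{definition}
Let $O_x$ be the translates of an operator and $\hat O_k=L^{-3/2}\int e^{-ikx}O_x\,dx$. For admissible $\psi$ the norm $\|O_x\psi\|$ does not depend on $x$, and its square is $L^{-3}\sum_k\|\hat O_k\psi\|^2$. Consequently
\begin{equation}\label{eq:Pl}
\|(\check m*O)_x\psi\|\leq|m|_\infty\|O_x\psi\|.
\end{equation}
For a family $O=(O_{\sigma,x})$ and a weight $w\geq0$ we write $\|O\|_w^2=L^{-3}\sum_{k,\sigma}w_\sigma(k)\|\hat O_{k,\sigma}\psi\|^2$.

\begin{lemma}\label{lem:basic}
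Let $\psi$ be admissible. The following hold for legs with arbitrary spins and positions.
\begin{itemize}
\item[(i)] $\nu\leq C\zeta$ and $\|c_{\sigma,x}[m]\psi\|\leq|m|_\infty\sqrt\nu$. For a high leg, $\sqrt\nu$ can be replaced by $\omega$.
\item[(ii)] A product of two annihilators has expectation zero.
\item[(iii)] A product $O$ of three low annihilators satisfies $\|O\psi\|\leq C\omega$.
\item[(iv)] A product $O$ of four low legs satisfies $|\ev O_\psi-\ev O_\Omega|\leq C\zeta$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:dos}, $\nu\leq C\delta+\omega^2/\delta$, and we take $\delta=\min\{\omega,1\}$. The rest of (i) follows from $\|c_{\sigma,x}[m]\psi\|^2=L^{-3}\sum_km(k)^2\|\hat c_{k,\sigma}\psi\|^2$.

For (ii), the operator $\hat c_{k,\sigma}\hat c_{k',\sigma'}$ changes the total momentum unless $k'=-k$. In that case it changes the number of particles of spin $\sigma$.

For (iii), let $O^t$ be obtained by replacing each multiplier $m$ with $m^t$, so that $O=-\int_0^\infty\partial_tO^t\,dt$. We anticommute the differentiated leg to the right. Since $\eps\leq C\min\{\eps,1\}$ on low momenta, \eqref{eq:lowm} gives $\|c[\eps m^t]\psi\|\leq Cn(t)\omega$. The other two legs have norm at most $Cn(t)$, and $n^3$ is integrable.

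For (iv) we put $O$ in normal order. The constant term is $\ev O_\Omega$. Terms containing both a creator and an annihilator are bounded by $C\nu$. The other terms are covered by (ii) and (iii).
\end{proof}

\section{The correlation structure}\label{sec:corr}
In this section and the next, $V\geq0$ is \emph{bounded}, radial and supported in $|x|\leq3R$. No constant depends on $\|V\|_\infty$. Let $f=1-\varphi$ be the minimizer in \eqref{eq:a} and $g=Vf$. We recall from \cite[Appendix C]{LSSY} that $0\leq f\leq1$, $-2\Delta\varphi=g$ and $\int g=8\pi a$. Therefore $\hat g(k)=\int ge^{-ikx}$ is real and even, and
\begin{equation}\label{eq:g}
|\hat g(k)|\leq CR,\qquad|\hat g(k)-8\pi a|\leq CR^3k^2,\qquad\kappa:=\int g\varphi=\int\frac{dk}{(2\pi)^3}\frac{\hat g(k)^2}{2k^2}.
\end{equation}
At fixed $L$ and fixed particle numbers, the algebraic identities below are justified by first cutting off $\hat g$ at large momenta, since $\hat g$ is square summable and $\eps\geq R^2$. We write $\up,\dn$ for a pair of spins $\sigma<\sigma'$, and $\sum_{\up<\dn}$ for the sum over such pairs.

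\subsection{Completing the square in the interaction}
Let $\chi$ and $\chi_1$ be the indicator functions of $|k|\leq2$ and $|k|\leq15$. Let $\theta,\theta_1$ be smooth radial functions with values in $[0,1]$. We require that $\theta=0$ for $|k|\leq10$ and $\theta=1$ for $|k|\geq11$, while $\theta_1=0$ for $|k|\leq5$ and $\theta_1=1$ for $|k|\geq6$. For each pair of spins, define
\[
B_x=a_{\dn,x}[\chi]\,a_{\up,x}[\chi]=B^0_x+B^1_x,\qquad B^0_x=d^*_{\dn,x}d^*_{\up,x}.
\]
The operator $B_x$ carries momentum at most $4$. Each of the three terms of $B^1_x$ contains an annihilator. We put
\begin{gather*}
\mathbb Q=\sum_{\up<\dn}\int dxdy\,V(x-y)\,\big|a_{\dn,y}a_{\up,x}-f(x-y)B_x\big|^2,\qquad\mathbb B=\sum_{\up<\dn}\int dx\,B_x^*B_x,\\
\mathbb W^{\rm high}=\sum_{\up<\dn}\int dx\,a^*_{\up,x}[\theta_1]\,a^*_{\dn,x}[\theta\hat g]\,B_x+\hc,\\
\mathbb W^{\rm low}=8\pi a\sum_{\up<\dn}\int dx\,\big(a^*_{\up,x}[\chi_1]\,a^*_{\dn,x}[1-\theta]\,B_x+\hc\big)-8\pi a\,\mathbb B,
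\end{gather*}
where $|A|^2=A^*A$. Let $\mathbb V^\parallel\geq0$ be the interaction between particles of equal spin.

The normal ordered quartic part of $\mathbb W^{\rm high}+\mathbb W^{\rm low}$ can be written as $X+X^*$, where $X$ is a sum of at most $C$ normal ordered \emph{monomials}
\[
M=\gamma\int dx\,\ell_{1,x}\ell_{2,x}\ell_{3,x}\ell_{4,x},\qquad|\gamma|\leq CR,
\]
each with at least two creators among its legs $\ell_j$. The \emph{low monomials} come from $\mathbb W^{\rm low}$ and have four low legs. The \emph{high monomials} are obtained by expanding $B_x$ in $R\int c^*_{\up,x}[\theta_1]c^*_{\dn,x}[\theta\hat g/R]B_x$. They have two high creators and two low legs. The terms with four creators in the adjoint term of $\mathbb W^{\rm low}$ and in $-8\pi a\mathbb B$ cancel. So the part of $X$ with four creators is
\begin{equation}\label{eq:X0}
X^0=\sum_{\up<\dn}\int dx\,c^*_{\up,x}[u_\up]\,c^*_{\dn,x}[u_\dn\tilde g]\,B^0_x,\qquad\tilde g=\theta\hat g+8\pi a(1-\theta).
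\end{equation}
It consists of one high and one low monomial for each pair of spins.

\begin{lemma}\label{lem:first}
Let $e_1$ denote $\HY(\br)$ without the terms $a^2e_2$. For admissible $\psi$,
\[
L^{-3}\ev{\mathcal H}=e_1+L^{-3}\ev{\mathbb H+X+X^*+\kappa\mathbb B+\mathbb Q+\mathbb V^\parallel}+\mathcal O(R^3+R\omega^2).
\]
\end{lemma}
\begin{proof}
The kinetic energy equals that of $\Omega$ plus $\ev{\mathbb H}-R^2\nu L^3$, and $R^2\nu\leq CR^2\zeta\leq C(R^3+R\omega^2)$. We expand the square in $\mathbb Q$ and use $\int Vf^2=8\pi a-\kappa$. This shows that the interaction between different spins equals
\[
\mathbb Q+\sum_{\up<\dn}\int dx\,\big(a^*_{\up,x}a^*_{\dn,x}[\hat g]B_x+\hc\big)-(8\pi a-\kappa)\mathbb B.
\]
We split $\hat g=\theta\hat g+(1-\theta)\hat g$. By momentum conservation we may insert $\theta_1$, respectively $\chi_1$, in the first operator. By \eqref{eq:g}, replacing $(1-\theta)\hat g$ with $8\pi a(1-\theta)$ costs at most $CR^3L^3$ in operator norm. We arrive at $\mathbb Q+\mathbb W^{\rm high}+\mathbb W^{\rm low}+\kappa\mathbb B$.

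Normal ordering produces no contractions in $\mathbb W^{\rm high}$. In $\mathbb W^{\rm low}$ it produces
\[
\frac{8\pi a}{L^3}\sum_{\up<\dn}\big(N^F_\up N^F_\dn+N^F_\dn(\mathcal N^\chi_\up-N^F_\up)+N^F_\up(\mathcal N^\chi_\dn-N^F_\dn)\big),\qquad\mathcal N^\chi_\sigma=\sum_{|k|\leq2}\hat a^*_{k,\sigma}\hat a_{k,\sigma}.
\]
On $\psi$, the operator $N^F_\sigma-\mathcal N_\sigma^\chi$ counts particles with $|k|>2$. Its expectation thus lies in $[0,L^3\omega^2]$.
\end{proof}

\subsection{Completing the square in the kinetic energy}
\begin{definition}[Active legs]
In a high monomial coming from $B^1$, the two high legs are active. In a low monomial with exactly three creators, these three legs are active. In all other monomials, all four legs are active. We obtain $M^t$ from $M$ by replacing the multiplier $m$ of each active leg with $m^t$.
\end{definition}
We have $M=-\int_0^\infty\partial_tM^t\,dt$. In each term of $-\partial_tM^t$ we move the differentiated leg to the left, after taking the adjoint if that leg is an annihilator. This gives
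\[
X+X^*=\sum_\alpha\gamma_\alpha\int_0^\infty dt\int dx\,c^*_{\sigma_\alpha,x}[\eps m^t_\alpha]\,\tau^t_{\alpha,x}+\hc,
\]
where $\alpha$ labels a monomial together with one of its active legs, the \emph{main leg}. The operator $\tau^t_{\alpha,x}$ is a normal ordered product of three legs, at least one of which is a creator. There are three types of labels.
\begin{itemize}
\item[(L)] All legs are low. If $\tau_\alpha$ has one or three creators, all its legs are active. If it has two, they are active and the annihilator is not.
\item[(H1)] The main leg is high, and $\tau_\alpha$ is a high creator times two legs with momenta $|k|\leq2$.
\item[(H2)] The main leg is a hole, and $\tau_\alpha$ consists of two high creators and a hole creator.
\end{itemize}
We define
\begin{equation}\label{eq:T}
T_{\sigma,x}=\sum_{\alpha:\,\sigma_\alpha=\sigma}\gamma_\alpha\int_0^\infty dt\,\big((m^t_\alpha)^\vee*\tau^t_\alpha\big)_x,\qquad\mathbb G_w=\sum_{k,\sigma}w_\sigma(k)\{\hat T^*_{k,\sigma},\hat T_{k,\sigma}\}.
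\end{equation}
Then $X+X^*=\sum_{k,\sigma}\eps_\sigma(k)(\hat c^*_{k,\sigma}\hat T_{k,\sigma}+\hc)$, and hence
\begin{equation}\label{eq:square}
L^{-3}\ev{\mathbb H+X+X^*}=S+S'-L^{-3}\ev{\mathbb G_\eps},\qquad S=\|c+T\|_\eps^2,\quad S'=\|T^*\|_\eps^2.
\end{equation}
We split $T=T^0+T^1$, where $T^0$ comes from $X^0$. Note that
\begin{equation}\label{eq:Y}
\hat T^0_{k,\sigma}=[\hat c_{k,\sigma},Y],\qquad Y=\int_0^\infty(X^0)^t\,dt,\qquad T^1\Omega=T^*\Omega=0.
\end{equation}

\begin{proposition}[The anticommutator]\label{pro:G}
Let $\psi$ be admissible and $0\leq w\leq\min\{\eps,1\}$. Then
\[
\big|\ev{\mathbb G_\eps-\kappa\mathbb B}_\psi-\ev{\mathbb G_\eps-\kappa\mathbb B}_\Omega\big|+\big|\ev{\mathbb G_w}_\psi-\ev{\mathbb G_w}_\Omega\big|\leq CR^2\zeta L^3.
\]
\end{proposition}
\begin{proof}
We also allow $w=\eps$ and treat both cases together. By translation invariance,
\[
L^{-3}\ev{\mathbb G_w}=\sum_{\sigma_\alpha=\sigma_\beta}\gamma_\alpha\gamma_\beta\int_0^\infty\!dt\int_0^\infty\!ds\int dy\,K_0(x-y)\,\ev{\{(\tau^t_{\alpha,x})^*,\tau^s_{\beta,y}\}},\qquad K_0=(wm^t_\alpha m^s_\beta)^\vee.
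\]
We expand by Wick's theorem. The terms without contraction cancel, because both factors are odd. A term with $j\in\{1,2,3\}$ contractions is a product of $j$ kernels $K_i(x-y)$ and a normal ordered product $O$ of $6-2j$ legs. The terms with $j=3$ do not depend on the state, and the others vanish in $\Omega$. It suffices to bound the terms with $j=1,2$ by $C\zeta$ times an integrable function of $(t,s)$. We use two rules.
\begin{itemize}
\item In the $y$-integral we estimate two of the kernels $K_0,\dots,K_j$ in $L^2$. For $j=2$ we estimate the third in $L^\infty$.
\item If $O$ is \emph{mixed}, meaning that it contains a creator and an annihilator, we let one of each, of our choice, act on $\psi$. This gives a factor $C\nu$. If $O$ is not mixed, then $\ev O=0$ for $j=2$. For $j=1$ we then get a factor $C\omega$ by letting one high leg or three low legs act on $\psi$. All remaining legs are estimated in norm.
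\end{itemize}
The second rule is Lemma \ref{lem:basic}.

\smallskip\noindent\underline{Both labels of type (L).} By symmetry let $t\geq s$. We have $\|K_0\|_2\leq Cn(t)^3$. If $j=2$, one of the contracted legs of $\tau_\alpha$ is active, and its kernel is at most $Cn(t)^2$ in $L^\infty$. The term is thus at most $Cn(t)^5\nu$.

Let $j=1$ and let $O$ be mixed. An inactive leg of $\tau^*_\alpha$ is a creator, and an inactive leg of $\tau_\beta$ is an annihilator. So we can arrange that the two legs estimated in norm are active. Each of them gives at most $Cn(s)$. If the contracted leg of $\tau_\alpha^*$ is active, then $\|K_1\|_2\leq Cn(t)$. If it is not, the other two legs of $\tau^*_\alpha$ are active annihilators, and one of them is estimated in norm by $Cn(t)$. In both cases the term is at most $Cn(t)^4n(s)\nu$.

If $j=1$ and $O$ is not mixed, one of $\tau_\alpha,\tau_\beta$ has three creators and the other has one. All legs are then active, and we get $Cn(t)^4n(s)\omega$. These bounds suffice, since $\int_0^\infty dt\,n(t)^4\int_0^tds\,n(s)\leq C$.

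\smallskip\noindent\underline{$\alpha$ of type (H1) or (H2), $\beta$ of type (L).} Every kernel contains a low multiplier. Thus $\|K_0\|_2\leq Cn(s)^3$, and the other kernels are bounded in $L^2$ and in $L^\infty$. The operator $\tau_\alpha^*$ has at most two high legs, and they are annihilators. If any of them is left in $O$, we let one act on $\psi$. So at most one high leg is estimated in norm. Each of the two high legs of the monomial supplies a factor $e^{-t}$. The term is at most $C\zeta\,t^{-3/4}e^{-t}n(s)^3$. The case with $\alpha$ and $\beta$ exchanged is the same.

\smallskip\noindent\underline{Both labels of type (H2).} Now $K_0$ is bounded in $L^2$ and in $L^\infty$, and $O$ is mixed. If only the holes are contracted, one high leg of each factor acts on $\psi$ and the other two give $C(ts)^{-3/4}$. Otherwise all high legs left in $O$ act on $\psi$, and each of the at most two high kernels gives $C(t+s)^{-3/4}$ in $L^2$. With the exponential factors, every term is at most $C\nu(ts)^{-3/4}e^{-t-s}$. If one label is of type (H1) and the other of type (H2), then $K_0=0$.

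\smallskip\noindent\underline{Both labels of type (H1).} Here we do not expand completely. Write $\tau^t_{\alpha,x}=P_\alpha^*A_\alpha$ and $\tau^s_{\beta,y}=P_\beta^*A_\beta$, where the $P^*$ are the high creators. The high legs commute with the $A$'s and their adjoints, so
\[
\{A_\alpha^*P_\alpha,P_\beta^*A_\beta\}=\{P_\alpha,P_\beta^*\}A_\alpha^*A_\beta+P_\beta^*[A_\beta,A_\alpha^*]P_\alpha.
\]
Each term of the commutator contains a low kernel, so its norm is bounded in $L^2(dy)$. By \eqref{eq:highm}, the second summand contributes at most $C\nu(t+s)^{-7/4}e^{-t-s}$, which is integrable. It vanishes in $\Omega$.

If $w\leq1$, the product of $K_0$ and $\{P_\alpha,P_\beta^*\}$ has $L^1$ norm at most $C(t+s)^{-3/2}e^{-t-s}$. Lemma \ref{lem:basic}(iv) then handles the first summand, and the claim on $\mathbb G_w$ follows.

It remains to treat the first summand for $w=\eps$. It vanishes unless $\alpha$ and $\beta$ belong to the same pair of spins. Put $B^t=(B^0)^t+B^1$, where $(B^0)^t$ has the multipliers $v^t_\dn$ and $v^t_\up$. The sum over all labels belonging to one pair is
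\[
\int_0^\infty\!dt\int_0^\infty\!ds\int dy\,\mathcal K_{t+s}(x-y)\,\ev{(B^t_x)^*B^s_y}.
\]
Here $\|\mathcal K_t\|_1\leq CR^2t^{-5/2}e^{-t}$ by \eqref{eq:highm}. For $|p|\leq4$, the Fourier coefficients of $\mathcal K_t$ are
\[
\hat{\mathcal K}_t(p)=L^{-3}\sum_k\theta(k)^2\hat g(k)^2\,\mathcal E(k,p)\,e^{-t\mathcal E(k,p)},\qquad\mathcal E(k,p)=\eps_\dn(k)+\eps_\up(p-k).
\]
We have $|v^t-v|\leq Ct$, and $(t+s)^{-3/2}e^{-t-s}$ is integrable. By Lemma \ref{lem:basic}(iv), replacing $B^t$ and $B^s$ with $B$ therefore changes $\ev\cdot_\psi-\ev\cdot_\Omega$ by at most $CR^2\zeta$. After this replacement, the $t$- and $s$-integrals give $\ev{B_x^*(\check\Gamma*B)_x}$, where
\[
\Gamma(p)=L^{-3}\sum_k\frac{\theta(k)^2\hat g(k)^2}{\mathcal E(k,p)}\qquad(|p|\leq4).
\]
By \eqref{eq:g}, $L^{-3}\sum_k\theta^2\hat g^2/(2k^2)=\kappa+\mathcal O(R^2)$. We apply Lemma \ref{lem:kernel} with $\phi=\theta^2\hat g^2/R^2$. It shows that $\Gamma-\kappa$ acts on $B$ as convolution with a function of $L^1$ norm at most $CR^2$. The constant $\kappa$ reproduces $\kappa\mathbb B$, and Lemma \ref{lem:basic}(iv) bounds the rest.
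\end{proof}

\begin{proposition}[Energy identity]\label{pro:id}
For small $R$ and admissible $\psi$,
\begin{gather}
L^{-3}\ev{\mathcal H}=\HY(\br)+S+S'+L^{-3}\ev{\mathbb Q+\mathbb V^\parallel}+\mathcal O(R^3+R\omega^2),\label{eq:id}\\
\omega^2\leq C(S+R^2).\label{eq:apriori}
\end{gather}
\end{proposition}
\begin{proof}
The identity follows from Lemma \ref{lem:first}, \eqref{eq:square}, Proposition \ref{pro:G} and the value of $\ev{\kappa\mathbb B-\mathbb G_\eps}_\Omega$ given in Lemma \ref{lem:const}. For $w=\min\{\eps,1\}$, Proposition \ref{pro:G} and Lemma \ref{lem:const} give
\[
\omega^2=\|c\|_w^2\leq2S+2\|T\|_w^2\leq2S+2L^{-3}\ev{\mathbb G_w}\leq2S+CR^2(1+\omega^2).
\]
This implies \eqref{eq:apriori}.
\end{proof}

\section{Propagation estimates}\label{sec:prop}
In this section we assume in addition that
\begin{equation}\label{eq:soft}
\int V\leq CR,\qquad|\hat g(k)|\leq\frac{CR}{1+R|k|},\qquad\|g\|_2\leq CR^{-\frac32}.
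\end{equation}
With $Y$ as in \eqref{eq:Y}, let $\Phi_\lambda=e^{\lambda(Y^*-Y)}\Omega$ for $0\leq\lambda\leq1$, and let $\Phi=\Phi_1$. In first quantization $Y$ is a two-body operator whose kernel has finite rank and is built from $H^2$ functions. It conserves the momentum and the particle numbers. So $\Phi_\lambda$ is admissible and lies in $H^2$. For a family of operators $O_\lambda$ with $O_0\Omega=0$, Duhamel's formula gives
\begin{equation}\label{eq:Duh}
O_\lambda\Phi_\lambda=\int_0^\lambda d\lambda'\,e^{(\lambda-\lambda')(Y^*-Y)}\big(\partial_{\lambda'}O_{\lambda'}+[O_{\lambda'},Y^*-Y]\big)\Phi_{\lambda'}.
\end{equation}
Bounds involving several positions are meant for almost all positions.

\subsection{Bounds for commutators with $Y$}
Let $Z_{\sigma,x}=[b_{\sigma,x},Y]$. This is the part of $T^0_{\sigma,x}$ in which the main leg is a particle.

\begin{lemma}\label{lem:Z}
We have $\|Z_{\sigma,x}\|\leq CR$ and $\{b_{\sigma,y},Z_{\sigma,x}\}=0$. Moreover, the operator $D_{x,y}=\{b_{\dn,y},Z_{\up,x}\}=-\{b_{\up,x},Z_{\dn,y}\}$ satisfies
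\[
\|D_{x,y}-\varphi(x-y)B^0_x\|\leq CR\qquad\text{for }|x-y|\leq6R.
\]
\end{lemma}
\begin{proof}
For a label of type (H1) we have $\|(m^t_\alpha)^\vee\|_1\leq C$. For $t\leq1$ this holds because $\theta$, $\theta_1$, $\hat g/R$ and $e^{-tk^2}$ are Fourier transforms of measures of bounded mass. For $t\geq1$ it holds because $\theta e^{-t\eps}$ and $\theta_1e^{-t\eps}$ are bounded in $H^2(\mathbb R^3)$. Since $\|\tau^t_\alpha\|\leq Ct^{-3/4}e^{-t}$, such a label contributes at most $CR$ to $\|Z_{\sigma,x}\|$.

For type (L), write $A=((m^t_\alpha)^\vee*\tau^t_\alpha)_x=\int h(y)\tau_y\,dy$, where $\|h\|_2\leq Cn(t)$. We use $A^*A\leq\{A^*,A\}$, as in \cite{CHN}. By Wick's theorem, $\{\tau_y^*,\tau_z\}$ is a sum of terms $\pm K(y-z)O_z^*O'_y$. Here $K$ is a product of $j\geq1$ kernels, and $O,O'$ are products of $3-j$ annihilators. The Fourier coefficients of $K$ are bounded by $Cn(t)^{2j-2}$, and $\|O\|,\|O'\|\leq Cn(t)^{3-j}$. Plancherel's theorem gives $\|A\|^2\leq C\|h\|_2^2\,n(t)^4\leq Cn(t)^6$. Integrating over $t$ proves the first claim.

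Each monomial of $Y$ creates at most one particle of a given spin, which proves the second claim. The two expressions for $D_{x,y}$ agree by the Jacobi identity, and
\[
D_{x,y}=\int_0^\infty dt\int dz\,(u^t_\up)^\vee(x-z)\,(\tilde gu^t_\dn)^\vee(y-z)\,(B^0)^t_z.
\]
By the Cauchy--Schwarz inequality, the low monomial contributes at most $CR\int n^4\leq CR$ in norm. For the high monomial, the product of the two kernels has $L^1$ norm at most $CRt^{-3/2}e^{-t}$, and $\|(B^0)^t-B^0\|\leq Ct$. So we may replace $(B^0)^t$ with $B^0$, at a cost $CR$. What remains is the Fourier multiplier
\[
p\mapsto L^{-3}\sum_k\frac{\theta(k)\hat g(k)e^{ik(y-x)}}{\mathcal E(k,p)}
\]
applied to $B^0$ and evaluated at $x$. By \eqref{eq:soft}, Lemma \ref{lem:kernel} applies to $\phi(k)=\theta(k)\hat g(k)e^{ik(y-x)}/R$. It allows us to replace $\mathcal E(k,p)$ with $2k^2$, again at a cost $CR$. Since $\hat\varphi=\hat g/(2k^2)$ and $g\in L^2$, the resulting Riemann sum equals $\varphi(x-y)+\mathcal O(R)$ for large $L$, uniformly in $|x-y|\leq6R$.
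\end{proof}

Applying \eqref{eq:Duh} to $b_{\sigma,x}$ gives $\|b_{\sigma,x}\Phi_\lambda\|\leq CR$. There are as many holes as particles. Hence, in each state $\Phi_\lambda$,
\begin{equation}\label{eq:nu}
\omega^2\leq\nu\leq CR^2.
\end{equation}

\begin{lemma}\label{lem:comm}
Let $\tau_x$ be a product of at most three creators at $x$, with multipliers $m_i$. Then
\[
\|[\tau_x,Y^*]\Phi_\lambda\|\leq CR^2|\log R|\sum_i|m_i|_\infty\prod_{l\neq i}|m_l|_2.
\]
\end{lemma}
\begin{proof}
Let $M$ be a monomial of $X^0$. By Wick's theorem, $[\tau_x,(M^s)^*]$ is a sum of terms $\pm\gamma\,O_x^*(K*O')_x$. Here $K$ is a product of $j\geq1$ kernels, $O^*$ consists of the uncontracted legs of $\tau$, and $O'$ of the $4-j\geq1$ uncontracted annihilators. We bound the Fourier coefficients of $K$ by using $|mm'|_\infty$ for one contraction and $|mm'|_1\leq|m|_2|m'|_2$ for the others. We then apply \eqref{eq:Pl} and let one leg of $O'$ act on $\Phi_\lambda$. The result is $CR\sqrt\nu\,|m_i|_\infty\prod_{l\neq i}|m_l|_2$ for some $i$, times the norms of two legs of $M^s$.

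We can arrange that these two legs are not both high. If a high leg of $M$ is contracted, we use the supremum norm for that contraction. Otherwise we let a high leg act on $\Phi_\lambda$. The $s$-integral is therefore at most $C\int_0^\infty(n(s)^2+s^{-3/4}e^{-s})\,ds\leq C|\log R|$. We conclude with \eqref{eq:nu}.
\end{proof}

\subsection{Bounds for $S$ and $S'$}
\begin{proposition}\label{pro:S}
In the state $\Phi$ we have $S+S'\leq CR^3$.
\end{proposition}
\begin{proof}
By \eqref{eq:Pl} and \eqref{eq:T}, a label $\alpha$ contributes at most $CR\int dt\,|\sqrt\eps\,m^t_\alpha|_\infty\|\tau^t_\alpha\Phi\|$ to $\|T\|_\eps$. The same holds for $T^*$ and $[T^0,Y^*]$, with $\tau_\alpha$ replaced by $\tau_\alpha^*$ and $[\tau_\alpha,Y^*]$.

For $m=\theta\hat g/R$, assumption \eqref{eq:soft} gives
\[
|\sqrt\eps\,m^t|_\infty\leq CR^{-1}e^{-t},\qquad|m^t|_2\leq C\min\{R^{-1}t^{-\frac14},R^{-\frac52}\}e^{-t}.
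\]
Let $m_1,m_2$ be the two high multipliers of a high monomial, in either order. Together with \eqref{eq:highm} we obtain
\begin{align}
\int_0^\infty|\sqrt\eps\,m_1^t|_\infty|m_2^t|_2\,dt&\leq C\int_0^\infty\min\{t^{-\frac54},R^{-1}t^{-\frac34}\}\,dt\leq CR^{-\frac12},\label{eq:I1}\\
\int_0^\infty|m_1^t|_2|m_2^t|_2\,dt&\leq C\int_0^\infty\min\{R^{-1}t^{-1},R^{-\frac52}t^{-\frac34}\}e^{-t}\,dt\leq CR^{-1}|\log R|.\label{eq:I2}
\end{align}

\noindent\underline{Bound for $S'$.} We let an annihilator of $\tau_\alpha^*$ act on $\Phi$, a high one if there is any. The remaining integrand is bounded by $Cn(t)^2$, $Ct^{-1/2}e^{-t}$ and $Ct^{-3/4}e^{-t}$ for the types (L), (H1) and (H2). By \eqref{eq:nu}, $\sqrt{S'}\leq CR^2|\log R|$.

\smallskip\noindent\underline{Bound for $T^1$.} Each $\tau_\alpha$ occurring in $T^1$ contains an annihilator, which we let act on $\Phi$. For type (L) the other two legs are active, and the integrand is at most $Cn(t)^3$. For type (H1) we use \eqref{eq:I1}. Hence $\|T^1\|_\eps\leq CR^{1/2}\sqrt\nu\leq CR^{3/2}$.

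\smallskip\noindent\underline{Bound for $c+T^0$.} We apply \eqref{eq:Duh} to $O_\lambda=\hat c_{k,\sigma}+\lambda\hat T^0_{k,\sigma}$. By \eqref{eq:Y},
\[
\partial_\lambda O_\lambda+[O_\lambda,Y^*-Y]=\lambda[\hat T^0_{k,\sigma},Y^*].
\]
By Minkowski's inequality, $\|c+T^0\|_\eps$ is at most the supremum over $\lambda$ of $\|[T^0,Y^*]\|_\eps$ evaluated in $\Phi_\lambda$. We use Lemma \ref{lem:comm}. The $t$-integrals are bounded by $C\int n^3$ for type (L), by $CR^{-1/2}$ for type (H1), and by $CR^{-1}|\log R|$ for type (H2); see \eqref{eq:I1} and \eqref{eq:I2}. Thus $\|c+T^0\|_\eps\leq CR^2|\log R|^2\leq CR^{3/2}$.
\end{proof}

\subsection{Bounds at short distances}
\begin{proposition}\label{pro:short}
Let $x,y,z$ have mutual distances at most $6R$. Then, for all spins,
\begin{gather}
\|(a_{\dn,y}a_{\up,x}-f(x-y)B_x)\Phi\|+\|a_{\sigma,y}a_{\sigma,x}\Phi\|\leq CR,\label{eq:pair}\\
\|a_{\sigma',y}a_{\sigma,x}\Phi\|+\|a_{\sigma'',z}a_{\sigma',y}a_{\sigma,x}\Phi\|\leq C.\label{eq:dens}
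\end{gather}
\end{proposition}
\begin{proof}
For $O_\lambda=b_{\dn,y}b_{\up,x}+\lambda\varphi(x-y)B^0_x$, the operator in \eqref{eq:Duh} is
\[
\big(\varphi(x-y)B^0_x-D_{x,y}\big)+Z_{\up,x}b_{\dn,y}-Z_{\dn,y}b_{\up,x}+\lambda\varphi(x-y)[B^0_x,Y^*].
\]
Lemmas \ref{lem:Z} and \ref{lem:comm} and \eqref{eq:nu} give $\|O_\lambda\Phi_\lambda\|\leq CR$. In the same way $\|b_{\sigma,y}b_{\sigma,x}\Phi_\lambda\|\leq CR^2$. In particular, a product of two $b$'s applied to $\Phi_\lambda$ has norm at most $C$. The commutator of three $b$'s with $Y$ is a sum of terms $\pm Zbb$ and $\pm Db$, and $\|D\|\leq C$. So the same is true for three $b$'s.

Now we insert $a=b+d^*$ and anticommute the bounded operators $d^*$ to the left. This proves \eqref{eq:dens}. For \eqref{eq:pair} we write
\[
a_{\dn,y}a_{\up,x}-f(x-y)B_x=O_1+(d^*_{\dn,y}-d^*_{\dn,x})d^*_{\up,x}+d^*_{\dn,y}b_{\up,x}-d^*_{\up,x}b_{\dn,y}-f(x-y)B^1_x.
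\]
The second term has norm at most $C|x-y|$. The last three, applied to $\Phi$, have norm at most $C\sqrt\nu$. The case of equal spins is the same, since $(d^*_{\sigma,x})^2=0$.
\end{proof}

By \eqref{eq:pair} and $\int V\leq CR$ we have $\ev{\mathbb Q+\mathbb V^\parallel}_\Phi\leq CR^3L^3$. Inserting this, Proposition \ref{pro:S} and \eqref{eq:nu} into \eqref{eq:id}, we conclude that under assumption \eqref{eq:soft}
\begin{equation}\label{eq:softbound}
L^{-3}\ev{\mathcal H}_\Phi\leq\HY(\br)+CR^3.
\end{equation}

\section{The upper bound on the ground state energy density}\label{sec:up}
Let $V$ be as in Assumption \ref{asu}, with range $R$. Lemma \ref{lem:J} provides a function $0\leq J\leq1$ and a bounded potential $U$ satisfying \eqref{eq:soft}, such that $-2\Delta J+VJ=U$ in a weak sense. We write $J_{ij}=J(x_i-x_j)$, and similarly $V_{ij}$ and $U_{ij}$. Let $H^U$ be the Hamiltonian with potential $U$. The energy $E_L$ always refers to $V$.

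\begin{lemma}[Deleting close pairs]\label{lem:del}
Let $\Phi\in H^2$ be a normalized state with particle numbers $\bN$. There is a probability distribution $\pi$ on the set of $\bN'$ with $0\leq N'_\sigma\leq N_\sigma$ such that
\begin{align*}
\sum_{\bN'}\pi(\bN')E_L(\bN')&\leq\ev{H^U}_\Phi+\sum_{i,j,l\ \mathrm{distinct}}\int|\nabla J_{ij}||\nabla J_{il}||\Phi|^2,\\
\sum_{\bN'}\pi(\bN')|\bN-\bN'|&\leq\sum_{i\neq j}\int(1-J_{ij}^2)|\Phi|^2,
\end{align*}
where $|\bN-\bN'|=\sum_\sigma(N_\sigma-N'_\sigma)$.
\end{lemma}
\begin{proof}
Given the positions, join each pair $\{i,j\}$ by an edge with probability $1-J_{ij}^2$, independently. For $I\subset\{1,\dots,N\}$, let $z_I\geq0$ be the square root of the probability that $I$ is the set of isolated vertices. Then $\sum_Iz_I^2=1$, and
\[
z_I=\tilde z_I\prod_{\{i,j\}\cap I\neq\emptyset}J_{ij},
\]
where $\tilde z_I$ depends only on the positions outside $I$. Put $\Pi_i=\prod_{j\neq i}J_{ij}$. For $i\in I$ we have $z_I=\Pi_iz_{I,i}$, where $z_{I,i}^2$ is the probability that $I\setminus\{i\}$ is the set of isolated vertices of the graph with $i$ removed. Thus $z_{I,i}$ does not depend on $x_i$, and $\sum_{I\ni i}z_{I,i}^2=1$.

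Fix the positions outside $I$. Then $z_I\Phi$ is a fermionic wave function of the particles in $I$. Let $\bN_I$ be its particle numbers, and let $\pi$ be the distribution of $\bN_I$ under the weights $\|z_I\Phi\|^2$. The variational principle gives
\begin{align}
\sum_IE_L(\bN_I)\|z_I\Phi\|^2&\leq\sum_I\sum_{i\in I}\int|\nabla_i(z_I\Phi)|^2+\frac12\sum_{j\neq i}V_{ij}z_I^2|\Phi|^2\nonumber\\
&=\sum_i\int|\nabla_i(\Pi_i\Phi)|^2+\frac12\sum_{j\neq i}V_{ij}\Pi_i^2|\Phi|^2.\label{eq:del}
\end{align}
With $\Pi_{ij}=\prod_{l\neq i,j}J_{il}$ we have
\[
|\nabla_i(\Pi_i\Phi)|^2=\Pi_i^2|\nabla_i\Phi|^2+\sum_{j\neq i}\Big(\nabla_iJ_{ij}\cdot\nabla_i\big(J_{ij}\Pi_{ij}^2|\Phi|^2\big)-\Pi_i|\Phi|^2\,\nabla_iJ_{ij}\cdot\nabla_i\Pi_{ij}\Big).
\]
For almost all values of the other variables, $\phi=\Pi_{ij}^2|\Phi|^2$ lies in $H^1\cap L^\infty$ as a function of $x_i$. By \eqref{eq:J}, the first term in the bracket and the corresponding potential term in \eqref{eq:del} add up, after integration, to $\frac12\int U_{ij}J_{ij}\Pi_{ij}^2|\Phi|^2$. Since $0\leq J\leq1$, the first claim follows. The expected number of deleted particles is $\sum_i\int(1-\Pi_i^2)|\Phi|^2$, which gives the second.
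\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:up}]
Let $\tilde\br\in\mathcal D$, with filled Fermi sea numbers $\tilde\bN$. Let $\Phi$ be the state of Section \ref{sec:prop} for these densities and the potential $U$. By Lemma \ref{lem:J}, the scattering lengths of $U$ and $V$ differ by at most $CR^3$, the function $1-J$ vanishes for $|x|\geq3R$, and $\|\nabla J\|_1\leq CR^2$. Hence Lemma \ref{lem:del}, \eqref{eq:softbound} and \eqref{eq:dens} give
\begin{equation}\label{eq:mean}
\sum_{\bN'}\pi(\bN')E_L(\bN')\leq L^3\big(\HY(\tilde\br)+CR^3\big),\qquad\sum_{\bN'}\pi(\bN')|\tilde\bN-\bN'|\leq CR^3L^3.
\end{equation}

To select one sector we use the lower bound, whose proof in Section \ref{sec:low} is independent of the present section. It holds along every sequence with limit in $\mathcal D$. By compactness it therefore holds, for large $L$, uniformly in $\bN'\leq\tilde\bN$. With \eqref{eq:Lip} we find a constant $C_1$ such that
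\[
\Theta(\bN'):=\frac{E_L(\bN')}{L^3}-\HY(\tilde\br)+C_1\Big(\frac{|\tilde\bN-\bN'|}{L^3}+R^3\Big)\geq\frac{|\tilde\bN-\bN'|}{L^3}.
\]
By \eqref{eq:mean}, the mean of $\Theta$ is at most $C_2R^3$, where $C_2$ depends only on $q$. So there is an $\bN'$ with
\[
|\tilde\bN-\bN'|\leq C_2R^3L^3,\qquad E_L(\bN')\leq L^3\big(\HY(\tilde\br)+C_2R^3\big).
\]
We now choose $\tilde\rho_\sigma=\rho_\sigma+2C_2R^3$, which lies in $\mathcal D$ for small $R$ since $\rho=10^{-2}$. For large $L$ we have $N'_\sigma\geq N_\sigma$ for all $\sigma$, and hence $E_L(\bN)\leq E_L(\bN')$. The theorem follows from \eqref{eq:Lip}.
\end{proof}

\section{The lower bound on the ground state energy density}\label{sec:low}
\begin{proof}[Proof of Theorem \ref{thm:low}]
By monotone convergence in \eqref{eq:a}, the scattering length of $\min\{V,j\}$ tends to $a$ as $j\to\infty$. We fix $j$ such that it is at least $a-R^3$, and apply Proposition \ref{pro:id} to this bounded potential. We drop $\mathbb Q$ and $\mathbb V^\parallel$ and insert \eqref{eq:apriori}. Since $V\geq\min\{V,j\}$, we find for small $R$ and all admissible $\psi$ that
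\begin{equation}\label{eq:lower}
L^{-3}\ev{\mathcal H}\geq\HY(\br)+\tfrac12(S+S')-CR^3.
\end{equation}
The Hamiltonian conserves the total momentum. Hence $E_L(\bN^F)\geq L^3(\HY(\br)-CR^3)$.

For a general sequence $\bN$, we apply this with each nonzero $\rho_\sigma$ lowered by an arbitrarily small amount. For large $L$ the corresponding Fermi sea has at most $N_\sigma$ particles of spin $\sigma$. The monotonicity of $E_L$ and the continuity of $\HY$ conclude the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Define a weight which vanishes for the other spins and, for spin $\sigma$, equals $w(k)$ outside the Fermi ball and $w(-k)$ inside. We call it $w$ again. It is at most $C\min\{\eps,1\}$, and the quantity of interest is $\|c\|_w^2$.

Let $\psi$ be admissible. By \eqref{eq:apriori}, $\zeta\leq C(R+\sqrt S+S)$. Proposition \ref{pro:G} and Lemma \ref{lem:const} give
\[
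\big|\|T\|_w^2-L^{-3}\ev{\mathbb G_w}_\Omega\big|\leq C(S'+R^2\zeta),\qquad\|T\|_w^2\leq C(R^2+S).
\]
Moreover $\big|\|c\|_w-\|T\|_w\big|\leq C\sqrt S$. Using $R\sqrt S\leq R^{5/2}+R^{-1/2}S$ and then \eqref{eq:lower}, we get
\[
\big|\|c\|_w^2-L^{-3}\ev{\mathbb G_w}_\Omega\big|\leq CR^{\frac52}+CR^{-\frac12}\big(L^{-3}\ev{\mathcal H}-\HY(\br)+CR^3\big).
\]
Both $\|c\|_w^2$ and $\ev{\mathcal H}$ are expectations of translation invariant operators. So the inequality extends to superpositions of different total momenta. For the states in the corollary, Theorem \ref{thm:up} bounds the right side by $CR^{5/2}$. Lemma \ref{lem:const} identifies the main term.
\end{proof}

\appendix
\section{The scattering solution and the shell potential}\label{app:scatt}
\begin{lemma}\label{lem:J}
Let $V$ be as in Assumption \ref{asu}, with small range $R$ and $a>0$. There are radial functions $J$ and $U$ with the following properties.
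\begin{itemize}
\item[(i)] $0\leq J\leq1$, $J=1$ for $|x|\geq3R$, $\nabla J\in L^2$ and $\|\nabla J\|_1\leq CR^2$.
\item[(ii)] $U$ is nonnegative, bounded and supported in $|x|\leq3R$, and it satisfies \eqref{eq:soft}. Its scattering length $a_U$ satisfies $|a_U-a|\leq CR^3$.
\item[(iii)] For all $\phi\in H^1\cap L^\infty$,
\begin{equation}\label{eq:J}
\int2\nabla J\cdot\nabla(J\phi)+VJ^2\phi=\int UJ\phi.
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
The minimizer $f$ in \eqref{eq:a} is radial, nonnegative and nondecreasing in $r=|x|$, and it equals $1-a/r$ for $r\geq R$ \cite[Appendix C]{LSSY}. Let $J=\tilde af/a$ for $r\leq2R$. On the shell $2R\leq r\leq2R+R^3$ we continue $J$ by
\[
r^2J'(r)=\tilde a\big(1-R^{-3}(r-2R)\big),
\]
and beyond it by a constant. We choose $\tilde a$ such that this constant is $1$. This gives
\[
\frac1{\tilde a}=\frac1a-\frac1{2R}+\mathcal O(R),\qquad\tilde a\leq2a.
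\]
We have $\|\nabla J\|_2^2\leq CR$, and (i) follows from the Cauchy--Schwarz inequality.

Let $U=2\tilde aR^{-3}r^{-2}$ on the shell and $U=0$ elsewhere. Then $-2\Delta J=U$ for $r>R$. For $\phi$ supported in $r<2R$, \eqref{eq:J} is the Euler--Lagrange equation of \eqref{eq:a} for the variation $f\phi$. A partition of unity gives (iii).

Let $f_U$ be the scattering solution of $U$ and $g=Uf_U$. We have $\int U=8\pi\tilde a$ and $U\leq CR^{-4}$, so $\|g\|_2^2\leq CR^{-3}$. Also $\hat g(k)=\int g(x)\frac{\sin(|k||x|)}{|k||x|}\,dx$, with $|x|\geq2R$ on the support of $g$. This proves \eqref{eq:soft}. By Newton's theorem, on the shell
\[
1-f_U(x)=\int\frac{g(y)\,dy}{8\pi\max\{|x|,|y|\}}=a_U\Big(\frac1{2R}+\mathcal O(R)\Big).
\]
Inserting this in $8\pi a_U=\int Uf_U$ gives $1/a_U=1/\tilde a+1/(2R)+\mathcal O(R)=1/a+\mathcal O(R)$. Hence $|a_U-a|\leq CR\,a\,a_U\leq CR^3$.
\end{proof}

\section{Two momentum sums}\label{app:sums}
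\begin{lemma}\label{lem:kernel}
Let $\phi$ be square summable and vanish for $|k|\leq10$. Assume that $|\phi|\leq C$ and $|\phi(k)-\phi(-k)|\leq CR|k|(1+R|k|)^{-2}$. Then, for $|p|\leq4$, the numbers
\[
L^{-3}\sum_k\phi(k)\Big(\frac1{\mathcal E(k,p)}-\frac1{2k^2}\Big)
\]
are the Fourier coefficients of a function whose $L^1(\Lambda)$ norm is at most $C$.
\end{lemma}
\begin{proof}
For $|k|\geq10$ and $p\in\mathbb R^3$ with $|p|\leq5$, we have $\mathcal E=2k^2-2k\cdot p+p^2-k_\up^2-k_\dn^2+2R^2$. So the bracket equals $k\cdot p/(2|k|^4)$ plus a remainder which, together with its $p$-derivatives up to order two, is $\mathcal O(|k|^{-4})$. The first term is odd in $k$, and
\[
L^{-3}\sum_k\frac{|\phi(k)-\phi(-k)|}{|k|^3}\leq C\int_0^\infty\frac{R\,dr}{(1+Rr)^2}\leq C.
\]
Thus the sum is bounded in $C^2(\{|p|\leq5\})$. We multiply it by a smooth cut-off which equals $1$ for $|p|\leq4$. The product is bounded in $H^2(\mathbb R^3)$, so its inverse Fourier transform is bounded in $L^1(\mathbb R^3)$. The periodization of the latter is the required function.
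\end{proof}

\begin{lemma}\label{lem:const}
In the setting of Section \ref{sec:corr}, for large $L$,
\[
L^{-3}\ev{\kappa\mathbb B-\mathbb G_\eps}_\Omega=a^2\sum_{\up<\dn}e_2(\rho_\up,\rho_\dn)+\mathcal O(R^3).
\]
If $0\leq w\leq C\min\{\eps,1\}$, then $\ev{\mathbb G_w}_\Omega\leq CR^2L^3$. For the weight in the proof of Corollary \ref{cor}, $L^{-3}\ev{\mathbb G_w}_\Omega$ equals the main term of that corollary up to $\mathcal O(R^3)$.
\end{lemma}
\begin{proof}
By \eqref{eq:Y}, $\ev{\mathbb G_w}_\Omega=\langle Y\Omega,d\Gamma(w)Y\Omega\rangle$ and $Y\Omega=\mathbb H^{-1}X^0\Omega$. By \eqref{eq:X0}, $X^0\Omega$ is a combination of orthonormal vectors, in each of which two momenta $r,r'$ of the Fermi seas of spins $\up,\dn$ are replaced by $r+r'-k$ and $k$. The coefficients are $\pm L^{-3}\mathcal P\tilde g(k)$, and $\mathbb H$ has the eigenvalue $\Delta+4R^2$ on such a vector. Here $\mathcal P$ and $\Delta$ are as in \eqref{eq:e2}, with $p=r'-k$. As $L\to\infty$, the contribution of one pair to $L^{-3}\ev{\kappa\mathbb B-\mathbb G_\eps}_\Omega$ therefore tends to
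\begin{equation}\label{eq:int}
\frac1{(2\pi)^9}\int_{|r|<k_\up}dr\int_{|r'|<k_\dn}dr'\int dk\,\Big(\frac{\hat g(k)^2}{2k^2}-\frac{\mathcal P\,\tilde g(k)^2}{\Delta+4R^2}\Big).
\end{equation}
Where $\mathcal P=1$, we have $\Delta\geq|r^2-k_\up^2|+|r'^2-k_\dn^2|+|k^2-k_\dn^2|$. So the set on which $\mathcal P=1$ and $\Delta\leq\delta\leq1$ has measure at most $C\delta^3$. It follows that
\begin{equation}\label{eq:D2}
\int dr\,dr'\,dk\,\mathcal P\Delta^{-2}\leq C.
\end{equation}

By \eqref{eq:D2}, dropping $4R^2$ in \eqref{eq:int} costs $\mathcal O(R^4)$. By \eqref{eq:g}, so does replacing $\hat g$ and $\tilde g$ with $8\pi a$ in the region $|k|\leq11$. For $|k|\geq11$ we have $\mathcal P=1$ and $\tilde g=\hat g$, and the even part in $k$ of $1/(2k^2)-1/\Delta$ is $\mathcal O(|k|^{-4})$. In this region the replacement thus costs at most
\[
CR^2\int\min\{1,R^2k^2\}|k|^{-4}\,dk\leq CR^3.
\]
We are left with
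\[
\frac{a^2}{8\pi^7}\lim_{\Xi\to\infty}\int dr\,dr'\int_{|k|\leq\Xi}dk\,\Big(\frac1{2k^2}-\frac{\mathcal P}\Delta\Big).
\]
In the term $\mathcal P/\Delta$ we may replace the ball $|k|\leq\Xi$ with the ball $|p|\leq\Xi$. Indeed, the two balls have the same volume, their symmetric difference has volume $\mathcal O(\Xi^2)$, and there $1/\Delta=1/(2\Xi^2)+\mathcal O(\Xi^{-3})$. The limit is therefore $a^2e_2(\rho_\up,\rho_\dn)$.

Similarly, the contribution of one pair to $L^{-3}\|Y\Omega\|^2$ tends to $(2\pi)^{-9}\int\mathcal P\tilde g^2(\Delta+4R^2)^{-2}$, which is at most $CR^2$ by \eqref{eq:D2}. This proves the second claim. For the last claim, the same integrand is multiplied by $w(r+p)+w(r)$, after naming the variables so that $r$ belongs to spin $\sigma$. This factor is at most $C\min\{1,\Delta\}$. By \eqref{eq:D2} and \eqref{eq:g} we may again drop $4R^2$ and replace $\tilde g$ with $8\pi a$, at a cost $\mathcal O(R^3)$.
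\end{proof}

\end{document}
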